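\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hq}{\mathbb H}
\newcommand{\ord}{\mathcal O}
\newcommand{\Pp}{\mathfrak P}
\newcommand{\Har}{\mathcal H}
\newcommand{\Sy}{\mathcal S}
\newcommand{\Lc}{\mathcal L}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\eps}{\epsilon}
\newcommand{\lap}{\lessapprox}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\title{Ternary Theta Series\\ and Sup-Norms on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}\Large\textbf{Abstract}\end{center}

We prove that an $L^2$-normalized Hecke eigenfunction $\phi$ of degree $\ell$ on the two-sphere, attached to the Hurwitz order, satisfies
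\[
\|\phi\|_\infty\ll\ell^{\frac25-\delta}
\]
for an absolute constant $\delta>0$. In terms of the Laplace eigenvalue the exponent is smaller than $\frac15$. The result is unconditional.

The previous record, $\ell^{\frac5{12}+\eps}$, was set by VanderKam in 1997 with the amplification method of Iwaniec--Sarnak. We use no amplifier. Our starting point is the theta correspondence, which Steiner, Khayutin--Steiner and Khayutin--Nelson--Steiner brought to the sup-norm problem through fourth moments. Two things are needed to make it effective on $S^2$.

The first is a reduction from four variables to three. The value of $\phi$ at a point is an average of its inner products with the Gaussian beams through that point. We square these inner products, without complex conjugation, and allow an arbitrary phase in front of each square. What results depends only on the components of $\phi\otimes\phi$ of degree close to $2\ell$, and these are seen only by quaternions of small trace. We then split off the trace and apply the Rallis inner product formula, as Nelson did in his work on quantum variance. This bounds $\phi$ by a weighted first moment of central values $L(\frac12,\psi)$ over a short range of weights.

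The second is a sharp estimate for that moment, over slightly fewer than $\ell^{\frac15}$ weights. This is a problem about exponential sums over the points of a four-dimensional lattice in a thin slab. The arbitrary phases prevent cancellation between slabs, but the position of the slab is averaged over a torus. Differencing and Poisson summation, with stationary phase on the torus, bring us to the exponent $\frac25$. A fifth derivative test in the dual sum takes us past it.

\tableofcontents

\chapter{Automorphic Forms}

\section{Quaternions and Spherical Harmonics}

Let $\Hq$ be Hamilton's quaternions, with generators $\qi,\qj$. Let $\ord$ be the Hurwitz order and $\Pp=(1+\qi)\ord$ its ideal of elements of even norm. Write $\gamma=\gamma'+\gamma''\qj$, where $\gamma',\gamma''\in\R+\R\qi$ are treated as complex numbers, and put
\[
z(\gamma)=\re\gamma'+i\re\gamma'',\qquad
t_\alpha\gamma=e^{\qi\alpha_1}\gamma'+e^{\qi\alpha_2}\gamma''\qj
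\quad\text{for }\alpha\in T=(\R/2\pi\Z)^2.
\]

The unit quaternions form the group ${\rm SU}(2)$, and $\Hq^\times$ acts on its representations through $\gamma/|\gamma|$. Let $\Sy_n={\rm Sym}^n\C^2$, normed so that $\|\zeta^n\|=\|\zeta\|^n$. We identify $S^2$ with the pure unit quaternions and give it the invariant probability measure. The group acts by conjugation, and we identify the space $\Har_l$ of spherical harmonics of degree $l$ isometrically with $\Sy_{2l}$.

Choose an orthonormal basis of $\C^2$ with $\qi e_\pm=\pm ie_\pm$ and $\qj e_\pm=ie_\mp$, and set
\[
\xi_\theta=2^{-\frac12}(e^{i\theta}e_++e^{-i\theta}e_-).
\]
The vectors $\xi_\theta^{2l}\in\Har_l$ are the Gaussian beams through the point $\qi$. Since $\qj\xi_0=i\xi_0$, we have for $|\gamma|=1$
\begin{equation}\label{coef}
\langle\gamma\xi_\theta^n,\xi_{\theta'}^n\rangle=z(t_\alpha\gamma)^n,\qquad
\alpha=(\theta-\theta',-\theta-\theta').
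\end{equation}

Write $f_j\in\Har_{k-j}$ for the components of $f$ in the Clebsch--Gordan decomposition $\Sy_k\otimes\Sy_k=\bigoplus_{j=0}^k\Har_{k-j}$. They are given by
\begin{equation}\label{cg}
(\zeta_1^k\otimes\zeta_2^k)_j=C_j\det(\zeta_1,\zeta_2)^j\,\zeta_1^{k-j}\zeta_2^{k-j},
\qquad C_j^2=\binom kj^2\binom{2k-j+1}j^{-1}.
\end{equation}
Thus $C_j^2\le k^j/j!$ always, and $C_j^2\ll(k/2)^j/j!$ for $j\le\sqrt k$. If $f$ is symmetric, only even $j$ occur.

\section{Hecke Operators}

Define $T_n=\frac1{24}\sum\gamma$, the sum being over $\gamma\in\ord$ with $|\gamma|^2=n$. Then $T_1$ is the projection onto the $\ord^\times$-invariants, $T_2$ is an involution there, and $T_2T_n=T_{2n}$.

For $l\ge1$ the invariants in $\Har_l$ have an orthonormal basis $\mathcal B_l$ of real functions with $T_n\psi=\sqrt n\,\lambda_\psi(n)\psi$. These are the \emph{Hecke eigenfunctions} of degree $l$, as in \cite{bss}. By Eichler's correspondence \cite{ei},
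\[
f_\psi(z)=\sum_{n\ge1}\lambda_\psi(n)\,n^{l+\frac12}e^{2\pi inz}
\]
is a newform of weight $2l+2$ on $\Gamma_0(2)$. Its Fricke eigenvalue is $-\sqrt2\lambda_\psi(2)$, so that $L(s,\psi)=\sum\lambda_\psi(n)n^{-s}$ has root number
\begin{equation}\label{root}
\varepsilon_\psi=(-1)^l\sqrt2\,\lambda_\psi(2).
\end{equation}
We use Deligne's bound, and the inequality $L(\frac12,\psi)\ge0$ (see \cite{guo}). The latter makes
\[
\Lc(F)=\sum_{\psi\in\mathcal B_l}L(\tfrac12,\psi)\,|\langle F,\psi\rangle|^2
\]
a non-negative Hermitian form on $\Har_l$.

\section{Parameters and Conventions}

Throughout, $\phi\in\mathcal B_\ell$ with $\ell$ large, and $c>0$ is a small absolute constant. Put
\[
k=2\ell,\qquad N=\sqrt k=X^{5+c},\qquad V=X^2,\qquad M=N/X,
\]
so that $k=VM^2$. We write $A\lesssim B$ for $A\ll k^{\eps}B$, where $\eps$ is arbitrarily small and may grow by a bounded factor from line to line. We write $A\lap B$ for $A\ll X^{O(c)}B$, with an absolute constant in the exponent.

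A quantity is \emph{negligible} if it is $O_A(k^{-A})$ for all $A$. Statements about supports hold up to negligible errors. Adapting the terminology of \cite{kpy}, we call $b$ \emph{inert at scales} $s=(s_i)$ if $\partial^\beta b\lesssim s^{-\beta}$ for each multi-index $\beta$.

Three elementary facts will be used repeatedly.
\begin{enumerate}
\item[(F1)] If a lattice has minimal distance $\gg1$, a rectangular box with sides $s_i$ contains $\ll\prod(1+s_i)$ of its points.
\item[(F2)] Suppose that $b$ is inert at scales $s$, and that $\Theta$ is real with $\partial^\beta\Theta\lesssim s^{-\beta}$ for $|\beta|\ge2$. Then $\int be^{i\Theta}$ is $\lesssim$ the measure of the part of the support on which $|\partial_i\Theta|\lesssim1/s_i$ for all $i$. To see this, cut into boxes with sides $s_i$ and integrate by parts.
\item[(F3)] For an algebraic map of bounded degree, the set of points with image in $U$ and Jacobian at least $\Delta$ has measure $\ll{\rm vol}(U)/\Delta$. This follows from the area formula and B\'ezout's theorem.
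\end{enumerate}

\chapter{Theta Lifting}

In this chapter we bound $\langle f,\phi\otimes\phi\rangle$ in terms of $\Lc$. Estimating a quaternary theta series by its Fourier coefficients on a Siegel domain is the method of \cite{st,ks,kns}. Its factorization into unary and ternary series, and the use of the Rallis formula for the ternary factor, follow Nelson \cite{nel}.

\section{Quaternary Theta Series}

\begin{lem}\label{quat}
Let $A(m)=\sum_{\psi\in\mathcal B_\ell}c_\psi\sqrt m\,\lambda_\psi(m)$, where $\sum|c_\psi|^2\ll1$. Then, up to a negligible error,
\[
|c_\phi|^2\lesssim k^{-2}\sum_{m\le2k}|A(m)|^2.
\]
\end{lem}

\begin{proof}
Put $\kappa=k+2$ and $G=\sum c_\psi f_\psi$, where the sum is restricted to $\lambda_\psi(2)=\lambda_\phi(2)$. The $m$-th Fourier coefficient of $G$ is $\tilde A(m)m^{\frac\kappa2-1}$, with $\tilde A(m)=\frac12(A(m)\pm A(2m))$. The function $y^\kappa G\ov{f_\phi}$ is invariant under the Fricke group of level 2, which has a fundamental domain inside $\mathcal D=\{|x|\le\frac12,\ y\ge\frac12\}$. Hence
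\begin{align*}
|c_\phi|^2\|f_\phi\|^4
&\ll\int_{\mathcal D}|G|^2y^{\kappa-3}\,dx\,dy\int_{\mathcal D}|f_\phi|^2y^{\kappa-1}\,dx\,dy\\
&\ll(4\pi)^{-2\kappa}\sum_m|\tilde A(m)|^2\,\Gamma(\kappa-2,2\pi m)
\sum_m\frac{\lambda_\phi(m)^2}m\,\Gamma(\kappa,2\pi m).
\end{align*}
The incomplete gamma function satisfies $\Gamma(s,x)\le\Gamma(s)\min(1,2^se^{-x/2})$. So the terms $m>k$ may be dropped, and the last sum is $\lesssim\Gamma(\kappa)$. By Hoffstein--Lockhart \cite{hl}, $\|f_\phi\|^2\gtrsim(4\pi)^{-\kappa}\Gamma(\kappa)$.
\end{proof}

\section{Ternary Theta Series}

Identify the pure quaternions in $\ord$ with $\Z^3$. For $F\in\Har_l$ put
\[
b_F(d)=\sum_{x\in\Z^3,\ |x|^2=d}F(x/|x|),\qquad
\theta_F(z)=\sum_{d\ge1}b_F(d)\,d^{\frac l2}e^{2\pi idz}.
\]
For even $l>0$, this is a cusp form of weight $l+\frac32$ on $\Gamma_0(4)$.

We need the following case of the Rallis inner product formula (\cite[\S6]{gt}; see also \cite{nel}). Let $\mathbf G$ be the special orthogonal group of the sum of three squares. Let $U$ be a vector in an irreducible automorphic representation $\pi$ of $\mathbf G$ which is not one-dimensional, and let $\varphi$ be an adelic Schwartz function in three variables. Suppose that at every odd $p$ the vector $U$ is spherical and $\varphi_p$ is the indicator function of $\Z_p^3$. Then the theta lift to the metaplectic ${\rm SL}_2$ satisfies
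\begin{equation}\label{rallis}
\|\theta(U,\varphi)\|^2=C\,L^{(2)}(\tfrac12,\pi)
\int_{\mathbf G(\R)\times\mathbf G(\Q_2)}\langle h\varphi,\varphi\rangle\langle hU,U\rangle\,dh.
\end{equation}
Here $L^{(2)}$ omits the factors at $2$ and $\infty$, and $C$ depends only on the measures. Lifts of inequivalent representations are orthogonal.

\begin{lem}\label{tern}
For even $l$ with $\frac k2\le l\le k$, and $F\in\Har_l$,
\[
\sum_{d\le8k}|b_F(d)|^2\ll k^{\frac32}\Lc(F).
\]
\end{lem}

\begin{proof}
Let $\psi\in\mathcal B_l$. In \eqref{rallis} take the $U$ whose restriction to $\mathbf G(\R)$ is $\sqrt{2l+1}\,\langle h\psi,\psi\rangle$. Take $\varphi_2$ to be the indicator function of $\Z_2^3$, and $\varphi_\infty(x)=|x|^l\psi(x/|x|)e^{-2\pi|x|^2}$. The order $\ord$ has class number one. By Schur orthogonality, $\theta(U,\varphi)$ therefore corresponds to a fixed multiple of $(2l+1)^{-\frac12}\theta_\psi$, and the integral is $\ll\|\varphi_\infty\|^2/(2l+1)$. Also $\|\varphi_\infty\|^2\asymp(4\pi)^{-l}\Gamma(l+\frac32)$. As $\theta_F=\theta_{T_1F}$, it follows that
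\[
\|\theta_F\|^2\ll(4\pi)^{-l}\,\Gamma(l+\tfrac32)\,\Lc(F).
\]
The strip $|x|\le\frac12$, $y\ge10^{-3}$ covers a fundamental domain a bounded number of times. Integrating over it gives
\[
\|\theta_F\|^2\gg(4\pi)^{-l}\,\Gamma(l+\tfrac12)\sum_{d\le8k}|b_F(d)|^2d^{-\frac12}.\qedhere
\]
\end{proof}

\section{Squares of Eigenfunctions}

The next inequality plays the part which the expansion of $f^2$ in doubled weight plays in the $L^4$ bound of Blomer--Khan--Young \cite{bky}.

\begin{thm}\label{square}
Let $f\in\Sy_k\otimes\Sy_k$ be symmetric, with $\|f\|\ll1$. Suppose that $f_j=0$ for $j>J$, where $1\le J\le N$. Then, up to a negligible error,
\[
|\langle f,\phi\otimes\phi\rangle|^2\lesssim\frac Jk\sum_j\Lc(f_j).
\]
\end{thm}

\begin{proof}
We may take $J$ even. To $f=\sum v\otimes v'$, with $v,v'\in\Sy_k=\Har_\ell$, attach the function $F(\gamma)=\sum\int_{S^2}(\gamma v)\,v'$. Then
\begin{equation}\label{theta}
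\frac1{24}\sum_{\gamma\in\ord,\ |\gamma|^2=m}F(\gamma)
=\sum_{\psi\in\mathcal B_\ell}\langle f,\psi\otimes\psi\rangle\sqrt m\,\lambda_\psi(m).
\end{equation}
The map $f\mapsto\sqrt{k+1}\,F$ is an isometry onto the spherical harmonics of degree $k$ on $S^3$, and it carries the diagonal action to conjugation. Separating variables, we get
\[
F(\cos\beta+\omega\sin\beta)=(k+1)^{-\frac12}\sum_j\chi_j(\beta)f_j(\omega)
\qquad(0\le\beta\le\pi,\ \omega\in S^2).
\]
Here $\chi_j$ is $\sin^{k-j}\beta$ times a polynomial of degree $j$ in $\cos\beta$. The function $y_j=\chi_j\sin\beta$ has norm $\asymp1$ in $L^2(0,\pi)$, and with $l=k-j$ it solves
\[
y_j''+\big((k+1)^2-l(l+1)\sin^{-2}\beta\big)y_j=0.
\]
By this equation the $\chi_j$ are orthogonal in $L^2(0,\pi)$. Moreover, if $G=\sum b_j\chi_j$ with $j\le J$ even, and $Y=G\sin\beta$, then
\[
\|Y'\|^2=(k+1)^2\|Y\|^2-\sum_jl(l+1)|b_j|^2\|\chi_j\|^2.
\]
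It follows that $\|G\|^2\ll\sum|b_j|^2$ and $\|Y'\|^2\ll kJ\|G\|^2$. For points $\beta_n$ spaced $\gg1/N$ apart, Gallagher's inequality now gives
\begin{equation}\label{sample}
\sum_n|Y(\beta_n)|^2\ll N\|Y\|^2+\|Y\|\,\|Y'\|\ll\sqrt{kJ}\sum_j|b_j|^2.
\end{equation}

Next, $G=\sin^{k-J}\beta\cdot p(\cos\beta)$ with $\deg p\le J$. The first factor is $\asymp1$ for $|\cos\beta|\le1/N$. Expanding $p$ in Legendre polynomials on that interval, we find that outside it
\[
G(\beta)\ll k\,\|G\|\,(2N)^J\exp(-\tfrac14k\cos^2\beta).
\]
So $F$ is supported on $k\cos^2\beta\lesssim J$.

The elements of $\ord$ of norm $m$ are the $\frac12(n+x)$ with $n\in\Z$, $x\in\Z^3$ and $n^2+|x|^2=4m$. For $m\le2k$, only those with $|n|\lesssim\sqrt J$ and $\sin\beta\asymp1$ contribute. For fixed $d=|x|^2\le8k$, the angles $\beta={\rm arccot}(n/\sqrt d)$ are spaced $\gg1/N$ apart. Apply Cauchy's inequality in $n$, then \eqref{sample} with $b_j=b_{f_j}(d)$, and then Lemma \ref{tern}:
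\[
\sum_{m\le2k}\Big|\sum_{|\gamma|^2=m}F(\gamma)\Big|^2
\lesssim\frac{\sqrt J}k\,\sqrt{kJ}\sum_j\sum_{d\le8k}|b_{f_j}(d)|^2
\ll kJ\sum_j\Lc(f_j).
\]
The theorem follows from \eqref{theta} and Lemma \ref{quat}.
\end{proof}

\chapter{Exponential Sums}

\section{Basic Setup}

Let $\Lambda\subset\Hq$ be the image of $\ord$ or $\Pp$ under a linear isometry. All estimates are uniform in $\Lambda$. Let $R=\tau N\gg1$, and introduce coordinates and a phase by
\[
x_1+iy_1=\frac{\gamma'}R,\qquad x_2+iy_2=\frac{V\gamma''}R,\qquad
g(x)=V\arctan\frac{x_2}{Vx_1}.
\]
Thus $M^2g(x)=k\arg z(\gamma)$ when $x_1>0$. A \emph{kernel of type} $(\tau,u)$ is a function
\[
\Phi(\gamma)=a(x,y)\,e^{2iM^2g(x)},
\]
where $a$ is supported on $x_1\asymp1$, $|x_2|\ll u$, $|y_i|\lesssim1/M$ and is inert at scales $(1,u,1/M,1/M)$. Define
\[
\mathcal I(\Phi)=\frac M{R^2}\int_T\Big|\sum_{\gamma\in\Lambda}\Phi(t_\alpha\gamma)\Big|\,d\alpha,
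\qquad u_0=X^{-\frac{19}{10}},\qquad\tau_1=(N/X^3)^{\frac12}=X^{1+\frac c2}.
\]

\begin{thm}\label{exp}
Let $c$ be sufficiently small, and let $\Phi$ have type $(\tau,u)$ with $u_0\le u\le1$. Then $\mathcal I(\Phi)\lesssim1$ in each of the following cases:
\begin{enumerate}
\item[\rm(a)] $\tau^2u\lesssim\tau_1^{-2}$;
\item[\rm(b)] $u=u_0$, $X^{-\frac1{10}}\le\tau\lesssim X^{\frac1{10}}$, and $\Lambda$ is conjugate to $\ord$;
\item[\rm(c)] $1\lesssim\tau\lesssim\tau_1$, and $|x_2|\asymp u$ on the support of $a$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of {\rm(a)} and {\rm(b)}]
For a given $\gamma$, the set of $\alpha$ with $t_\alpha\gamma$ in the support has measure
\begin{equation}\label{meas}
\lesssim M^{-1}\min\big(1,\tau/(X|\gamma''|)\big).
\end{equation}
By (F1), the points with $|\gamma''|\le Y$ contribute $\lesssim1+\tau Y/X$ to $\mathcal I(\Phi)$. In cases (a) and (b) the support has $|\gamma''|\lesssim1+Ru/V$. Hence $\mathcal I(\Phi)\lesssim1+\tau^2u\tau_1^2$, which proves (a).

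In case (b) this bound is $\lap X^{\frac3{10}}$, and the points with $|\gamma''|\le X/\tau$ contribute $\lesssim1$. For the others put $\Omega=|\gamma''|/\tau^2$, so that $1\le\Omega\lap X^{\frac65}$, and put $\Delta=1/(\tau X)\le X^{-\frac9{10}}$. Replace $\gamma$ by $\gamma+s$, and average smoothly over integers $|s|\le\tau X$. In the variable $s$, the amplitude is inert at scale $\tau X$ and the phase has second derivative $\ll\Omega/R\le\Delta^2$. So the average is negligible unless the first derivative is within $\lesssim\Delta$ of $2\pi\Z$. On the support that derivative is
\[
\pm2k|\gamma''|\,\frac{n}{(n^2+v^2)^{3/2}}+O(\Delta),\qquad\gamma'=n+v\qi .
\]
Fix $v$ and $\gamma''$, so that $n$ runs through a coset of $\Z$. The $n$-derivative of the main term has size $\Omega R^{-3}|v^2-2n^2|$. This is $\gg\Delta^{\frac12}\Omega/R$ for all but $O(R\Delta^{\frac12})$ values of $n$, and the total variation is $O(\Omega)$. Therefore $\lesssim R\Delta^{\frac12}+\Omega$ values of $n$ survive. We have saved $X^{-\frac9{20}}$, which is enough.
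\end{proof}

The rest of the chapter is the proof of (c). We may assume that $x_2$ has constant sign on the support. Note that $\tau\lap X$.

\section{Differencing}

Let $E=X^{c_1}$. The small absolute constant $c_1$ will be chosen first, and $c$ will be much smaller than $c_1$. Put
\[
\eta_2=\min(u,EX^{-\frac43}),\qquad\eta_1=E/(V^2\eta_2),
\]
so that $\eta_2/V\le\eta_1\le\eta_2\le u$. Write $1$ as an average of translates of a bump function on an $\eta_1\times\eta_2$ rectangle in the $x$-plane. Cauchy's inequality gives
\begin{gather*}
\mathcal I(\Phi)^2\ll\frac{M^2}{R^4}\,\frac u{\eta_1\eta_2}\,\Sigma=\frac{u\Sigma}{ED},
\qquad D=\tau^4M^2,\\
\Sigma=\int_T\sum_{\gamma,h\in\Lambda}\Phi(t_\alpha(\gamma+h))\,\ov{\Phi(t_\alpha\gamma)}\,
\varkappa(x(t_\alpha h))\,d\alpha,
\end{gather*}
where $\varkappa$ is a bump function at scales $(\eta_1,\eta_2)$. It suffices to prove
\begin{equation}\label{goal}
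u\Sigma/D\lap1.
\end{equation}
By \eqref{meas}, each $h$ contributes $\lesssim D$ to $\Sigma$. So we may discard those with $|h'|\le1$ and $|h''|\le X^c$.

For the other $h$, apply Poisson summation in $\gamma$. For $\nu$ in the dual lattice put
\begin{gather*}
h_1=\frac{h'}R,\qquad h_2=\frac{Vh''}R,\qquad
\nu_1=\frac{\pi R\nu'}{M^2},\qquad\nu_2=\frac{\pi R\nu''}{VM^2},\\
e^{i\alpha_j}h_j=p_j+ir_j,\qquad e^{i\alpha_j}\nu_j=n_j+im_j.
\end{gather*}
A length $1/M$ in $h_1,h_2,\nu_1,\nu_2$ corresponds to the respective lengths
\begin{equation}\label{units}
\tau X,\qquad\tau/X,\qquad\asymp1/(\tau X),\qquad\asymp X/\tau
\end{equation}
in $h',h'',\nu',\nu''$. After integration over $y$, the quantity $\Sigma/D$ becomes a constant multiple of $\sum_{h,\nu}(-1)^{h\cdot\nu}I(h,\nu)$, where
\begin{gather*}
I(h,\nu)=\int_T\int_{\R^2}b\,e^{2iM^2\Theta}\,dx\,d\alpha,\qquad
\Theta=g(x+\tfrac p2)-g(x-\tfrac p2)-x\cdot n,\\
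b=\varkappa(p)\,M^2\int a(x+\tfrac p2,y+\tfrac r2)\,\ov{a(x-\tfrac p2,y-\tfrac r2)}\,e^{-2iM^2y\cdot m}\,dy.
\end{gather*}
The amplitude $b$ is supported on $x_1\asymp1$, $|x_2|\asymp u$ and $|r_j|,|m_j|\lesssim1/M$. It is inert in $r$ and $m$ at scale $1/M$.

Insert in $b$ a smooth dyadic partition according to the sizes
\[
P\asymp|p_1|+|p_2|/V,\qquad Q\asymp|p_2|+uP.
\]
Then $P\ll\eta_1$ and $uP\ll Q\ll\min(\eta_2,VP)$. The corresponding lengths in $\Hq$ are $H=RP\asymp|z(t_\alpha h)|$ and $K=RQ/V$. Writing $H_*=H/\tau$ and $K_*=K/\tau$, we have $MP=H_*/X$ and $MQ=XK_*$. The choice of $\eta_1,\eta_2$ and the bound $u\ge u_0$ give
\begin{equation}\label{sizes}
uH_*^3\lap X^7,\qquad H_*\lap EX^{\frac{29}{10}},\qquad
K_*\lap EX^{\frac53},\qquad H_*K_*\lap EX^4.
\end{equation}

\begin{lem}\label{xint}
For fixed $\alpha$, the integral over $x$ is $\lesssim\min(1,1/(M^2P))$. If $H\le1$, it is negligible unless $|z(t_\alpha\nu)|\lesssim1$. If $H\ge1$, it is negligible unless all of the following hold:
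\begin{enumerate}
\item[\rm(i)] $|z(t_\alpha\nu)|\asymp H/\tau^2$ and $|n_1|\lesssim Q+1/M$;
\item[\rm(ii)] $z(t_\alpha h)$ lies within $\lesssim H/V+\tau X^{-\frac{11}{10}}$ of the line $\{z:\re(z\,z(t_\alpha\nu))=0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Use the variable $z=R(x_1+ix_2/V)$, and put $\mathfrak h=z(t_\alpha h)$ and $z_\pm=z\pm\frac12\mathfrak h$. The phase is $2k\im\log(z_+/z_-)$ minus a linear form. Its gradient, as a complex number, is
\[
-2ki\,\ov{\mathfrak h/(z_+z_-)}-2\pi z(t_\alpha\nu).
\]
On the support, $|z_\pm|\asymp R$ and $\arg z_\pm\ll u/V$. So the gradient is bi-Lipschitz in $z$ with constant $\lambda\asymp H/(\tau^2R)$.

Cut the support into a row of squares of side $s=uR/V$. By (F2), each contributes $\lesssim\min(s^2,1/\lambda)$. It contributes negligibly unless the gradient on it is $\lesssim\lambda s+1/s$, and this happens for $\lesssim1+1/(\lambda s^2)$ squares. The total is $\lesssim1/\lambda$, which is $1/(M^2P)$ in the measure $dx$. The remaining assertions are read off from the gradient, using $\lambda s\asymp uH/(\tau^2V)$ and $1/s\le X^{-\frac{11}{10}}/\tau$.
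\end{proof}

\section{Short Differences}

Here we prove \eqref{goal} for the terms with $\min(MP,MQ)\le X^{10c}$.

Suppose that $H\le1$. Then $|h''|\le X^c$, so $1<|h'|\lesssim\tau X$. The integral of $\min(1,1/(M^2|p_1|))$ over $\alpha_1$ is $\lesssim R/(M^2|h'|)$. Its sum over $h$ is
\[
\lap R\tau X/M^2\lap(\tau/X)^2.
\]
Since $|\nu'|\lesssim1$ and $|\nu''|\lap X/\tau$, there are $\lap(X/\tau)^2$ vectors $\nu$. The total is $\lap1$.

Suppose that $H\ge1$ and $MP\le X^{10c}$. For fixed $\alpha$ and $\nu$, Lemma \ref{xint}(ii) and \eqref{units} confine $h$ to a box with sides $\lap H,1,\tau X,1$. Each $h$ contributes $\lesssim R/(M^2H)$, so the sum over $h$ is again $\lap(\tau/X)^2$. We have $|\nu|\lap X/\tau$, and the condition $|m_1|\lesssim1/M$ confines $\alpha_1$ to measure $\lesssim(1+\tau X|\nu'|)^{-1}$. The sum of these measures over $\nu$ is $\lap(X/\tau)^2$. The total is $\lap1$.

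Suppose that $MP>X^{10c}$ and $MQ\le X^{10c}$. Then $|h''|,|\nu'|\lap1$. For fixed $\alpha$ there are $\lap H\tau X$ vectors $h$ and $\lap(H/\tau^2)(X/\tau)$ vectors $\nu$. Their contribution to $u\Sigma/D$ is
\[
\lap u\,\frac R{M^2H}\,\frac{H^2X^2}{\tau^2}\le uMP\ll MQ\lap1.
\]

\section{Long Differences}

From now on $MP,MQ>X^{10c}$. Then $|h_1|,|\nu_2|\lesssim P$ and $|h_2|,|\nu_1|\lesssim Q$, that is,
\[
|h'|\lesssim H,\qquad|h''|\lesssim K,\qquad|\nu'|\lesssim K/\tau^2,\qquad|\nu''|\lesssim H/\tau^2.
\]

\subsection{The Integrals}

Apply (F2) in all four variables, with the scale $1/(M\sqrt Q)$ for $x_1,\alpha_1,\alpha_2$ and the scale $\min(u,\sqrt Q/(MP))$ for $x_2$. The amplitude is inert at these scales because $MP,MQ>1$ and $P^2\ll uP\ll Q$.

For the phase, the second derivatives in $x$ are
\[
\Theta_{x_1x_1}\ll Q,\qquad\Theta_{x_1x_2}\ll P,\qquad\Theta_{x_2x_2}\ll Q/V^2.
\]
Their determinant is $\asymp-P^2$, by the proof of Lemma \ref{xint}. Also $\Theta_{x_i\alpha_j}\lesssim1/M$, and every derivative of order at least two in $\alpha$ is $\lesssim Q$, or $\lesssim P+Q$ if $x_2$ is involved. These bounds and their analogues for higher derivatives in $x$ verify the hypothesis of (F2). So $I(h,\nu)$ is $\lesssim$ the measure of the part of the support on which
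\begin{equation}\label{stat}
\Theta_{x_1},\Theta_{\alpha_1},\Theta_{\alpha_2}\lesssim\frac{\sqrt Q}M,\qquad
\Theta_{x_2}\lesssim\frac{(1+\vartheta)P}{M\sqrt Q},\qquad\vartheta:=\frac{\sqrt Q}{MPu}.
\end{equation}
Observe that $u\vartheta\ll1/X$ always, and that $\vartheta\ll1$ if $Q\ll P$.

Put $q=x_2p_1/x_1$, so that $|q|+|p_2|\asymp Q$. Since $g=(x_2/x_1)(1+O(V^{-2}))$, on the set \eqref{stat} we have
\begin{gather*}
x_1^2n_1=2q-p_2+o(Q),\qquad x_1^2n_2=-p_1+o(P),\\
x_1\Theta_{\alpha_1\alpha_1}=3q-p_2+o(Q),\qquad
x_1\Theta_{\alpha_2\alpha_2}=-q-p_2+o(Q),\qquad\Theta_{\alpha_1\alpha_2}=o(Q).
\end{gather*}
Eliminating the $x$-block from the Hessian changes the $\alpha$-block by
\[
\lesssim M^{-2}(Q/P^2+1/P)=o(Q).
\]

Call a point \emph{regular} if $|3q-p_2|$ and $|q+p_2|$ both exceed a small constant times $Q$. There the Hessian determinant has size $P^2Q^2$. By (F3), the regular points have measure
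\begin{equation}\label{reg}
\lesssim\frac{1+\vartheta}{M^4PQ}=(1+\vartheta)\,\frac{\tau^2}{M^2HK}.
\end{equation}

At an irregular point, $|q|\asymp|p_2|\asymp|n_1|\asymp Q\asymp uP$ and $|p_1|\asymp|n_2|\asymp P$. One of the two diagonal entries of the $\alpha$-block still has size $Q$. Apply (F3) to $x$ and that angle. The other angle is confined to measure $\lesssim1/(MP)$, by the bound on $r_1$ or on $m_2$. So the irregular points have measure
\begin{equation}\label{irreg}
\lesssim\frac{\sqrt Q}P\,\frac{\tau^2}{M^2HK}.
\end{equation}

It remains to count the pairs $(h,\nu)$. Those which contribute satisfy
\begin{equation}\label{align}
\im(h_j\ov{\nu_j})=r_jn_j-p_jm_j\lesssim(P+Q)/M\qquad(j=1,2).
\end{equation}
Let $C$ be a large constant.

\subsection{The Case $Q\le CP$}

Here $|\nu_2|\asymp P$. Fix $\nu$. By \eqref{align}, $h''$ lies in a rectangle with sides $\lesssim K$ and $\lap1$, and $h'$ lies in one with sides $\lesssim H$ and $\lesssim H/(1+\tau X|\nu'|)$. The last quantity is $\gtrsim1$. So the number of $h$ is
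\[
\lap\frac{(1+K)H^2}{1+\tau X|\nu'|}.
\]
There are $\lap(H/\tau^2)^2(1+Y)^2$ vectors $\nu$ with $|\nu'|\le Y$. Also $K\ll H/V\le\tau X$, by \eqref{sizes}. Summing dyadically, we find $\lap(1+K)H^4/\tau^4$ pairs. Since $K\ge\tau/X$, the regular points contribute to $u\Sigma/D$
\[
\lap u\,(1+K^{-1})\,\tau H_*^3X^{-8}\lap uH_*^3X^{-7}\lap1.
\]

For irregular points $\tau X|\nu'|\asymp MQ$, so the number of pairs is multiplied by $(1+K/\tau^2)^2/(MQ)$. By \eqref{irreg} and $Q\asymp uP$, their contribution is
\[
\lap(1+K^{-1})(1+K/\tau^2)^2\,\frac\tau X\,\big(uH_*^3X^{-7}\big)^{\frac12}.
\]
Here $\tau/X\le K\asymp\tau uH_*/V\lap\tau X^{\frac13}$. The product of the first two factors is therefore $\lap X/\tau$, and the contribution is $\lap1$.

\subsection{The Case $Q>CP$}

Now all points are regular, $|\nu_1|\asymp Q$, and $|\nu|\asymp H/\tau^2$. By Lemma \ref{xint}(ii) and \eqref{units}, the real inner products satisfy
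\[
h'\cdot\nu'-h''\cdot\nu''\lesssim|\nu|H/V.
\]
This condition and the two conditions \eqref{align} are linear in $h$, with orthogonal normals. They confine $h$ to a box $B_\nu$ with sides
\begin{equation}\label{box}
\lesssim H,\qquad\lesssim H/V,\qquad\lesssim\tau X,\qquad
\lesssim K\min\big(1,X/(\tau|\nu''|)\big).
\end{equation}
Summing (F1) over $\nu$, we find that the number of pairs is
\[
\lap H\Big(1+\frac HV\Big)\tau X\Big(1+\frac K{\tau^2}\Big)^2\,\frac{H(H+\tau XK)}{\tau^4}.
\]
By \eqref{reg}, their contribution to $u\Sigma/D$ is
\begin{equation}\label{total}
\lap\Big(u+\frac1X\Big)\Big(1+\frac HV\Big)\Big(1+\frac K{\tau^2}\Big)^2
\Big(\frac HK+\tau X\Big)\frac{H_*}{X^7}.
\end{equation}

If $K\le\tau^2$, then since $H/K\ll V$ this is $\lap H_*^2X^{-6}\lap E^2X^{-\frac15}$. If $K>\tau^2$, it is
\[
\lap\Big(u+\frac1X\Big)\Big(\frac{H_*^2K_*}{X^7}+\frac{H_*^3K_*}{X^9}
+\frac{H_*K_*^2}{X^6}+\frac{H_*^2K_*^2}{X^8}\Big).
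\]
By \eqref{sizes}, $(u+1/X)H_*^2\lap E^2X^{\frac{24}5}$, and the first three terms give $\lap E^3X^{-\frac1{10}}$. These bounds are acceptable when $c_1$ is small. The fourth term gives $\lap1$ unless
\begin{equation}\label{crit}
u\ge E^{-2}\qquad\text{and}\qquad H_*K_*\ge X^4,
\end{equation}
and in that case it gives $\lap E^2$.

\section{The Critical Range}

Assume \eqref{crit}. In this section we suppress factors $E^{O(1)}$, with absolute implied constants. We shall save $X^{-\frac1{90}}$ on \eqref{total}. The parameters are now
\[
P=X^{-\frac83},\qquad Q=X^{-\frac43},\qquad H=\tau X^{\frac73},\qquad
K=\tau X^{\frac53},\qquad M^2Q=X^{\frac{20}3}.
\]
Moreover $|h_1|\asymp|\nu_2|\asymp P$ and $|\nu_1|\asymp Q$, and all the bounds in \eqref{box} are at least $X^{\frac13}$.

Fix $\nu$, and write $\tilde h=(h_1/P,h_2/Q)$. The long axis of $B_\nu$ is spanned by the vector $h^*$ with $h_j^*=PQ\,\nu_j/|\nu_j|^2$. Every contributing $h$ satisfies
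\[
\tilde h=\lambda\tilde h^*+O(X^{-\frac43}),\qquad\lambda\in\R,\quad|\lambda|\asymp1.
\]
Choose $\mathbf e\in\Lambda$ within $O(1)$ of $X^{-\frac75}h^*$, and let $S=\lfloor X^{\frac14}\rfloor$. Then
\[
\tilde{\mathbf e}=X^{-\frac75}\big(\tilde h^*+O(X^{-\frac4{15}})\big),
\]
and $S\mathbf e$ lies in a small multiple of $B_\nu$. Replace $h$ by $h+s\mathbf e$ and average over $1\le s\le S$. This at most doubles the box. So it suffices to show that
\begin{equation}\label{line}
\sum_{s\le S}(-1)^{s\,\mathbf e\cdot\nu}I(h+s\mathbf e,\nu)\ll\frac{SX^{-\frac1{90}}}{M^4PQ}.
\end{equation}

Rescale by $x_2=(Q/P)\tilde x_2$, $p=(P\tilde p_1,Q\tilde p_2)$ and $n=(Q\tilde n_1,P\tilde n_2)$. On bounded sets with $x_1\asymp1$, the function $\Theta/Q$ differs from
\[
\Theta_0=-\frac{\tilde x_2\tilde p_1}{x_1^2}+\frac{\tilde p_2}{x_1}-x_1\tilde n_1-\tilde x_2\tilde n_2
\]
by $O(P^2+Q^2/(VP)^2)=O(X^{-\frac43})$. The same holds for all derivatives in $(x_1,\tilde x_2,\alpha,\tilde h)$.

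For $\tilde h=\lambda\tilde h^*$, the function $\Theta_0$ has critical points at which both $e^{i\alpha_j}\nu_j$ are real, $\tilde x_2=0$ and $x_1^2=-\tilde p_1/\tilde n_2$. The set \eqref{stat} lies within $o(1)$ of these points. At each of them the Hessian is block diagonal. Its $x$-block has determinant $-4\tilde p_1^2/x_1^6$, and its $\alpha$-block is ${\rm diag}(x_1\tilde n_1,-\tilde p_2/x_1)$. So they are uniformly non-degenerate, and they continue smoothly to nearby $\tilde h$.

The critical value $\Xi_0(\tilde h)$ equals $2\tilde p_2/x_1$ on the axis, and this has size $1$. It is homogeneous of degree $\frac12$ in $\tilde h$, because multiplying $\tilde h$ by $t^2$ and $(x_1,\tilde x_2)$ by $t$ multiplies $\Theta_0$ by $t$. The corresponding critical value $\Xi$ of $\Theta/Q$ is within $O(X^{-\frac43})$ of $\Xi_0$ in the $C^5$ norm. Since $\tilde{\mathbf e}$ is almost radial,
\begin{equation}\label{fifth}
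\Big|\frac{d^5}{ds^5}\,2M^2Q\,\Xi(\tilde h+s\tilde{\mathbf e})\Big|\asymp M^2Q\,X^{-7}=X^{-\frac13}.
\end{equation}

In the rescaled variables $b$ is inert at scales at least $X^{-\frac83}$, while $(M^2Q)^{-\frac12}=X^{-\frac{10}3}$. The stationary phase expansion \cite[Theorem 7.7.5]{ho}, taken to sufficiently many terms, gives
\[
I(h+s\mathbf e,\nu)=\frac1{M^4PQ}\Big(\sum A(s)\,e^{2iM^2Q\,\Xi(\tilde h+s\tilde{\mathbf e})}+O(X^{-1})\Big).
\]
The sum is over the critical points, and $A(s)$ is the value of $b$ times a smooth Hessian factor. The values of $x,p,r,m$ at a critical point are algebraic functions of $s$ of bounded degree, so they have boundedly many intervals of monotonicity. In each of these variables $b$ is inert at the scale of its support. Hence $A$ has size and total variation $\lesssim1$.

By van der Corput's test \cite[Theorem 5.13]{ti}, an exponential sum of length at most $S$ whose phase has fifth derivative of size $\mu$ is $\ll S\mu^{\frac1{30}}+S^{\frac78}\mu^{-\frac1{30}}$. With \eqref{fifth} and partial summation, this proves \eqref{line}.

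The critical range therefore contributes $\ll E^{O(1)}X^{-\frac1{90}}$. Choose $c_1$ so small that this and the bounds of the previous section are $\ll1$. Then \eqref{goal} holds, and $\mathcal I(\Phi)^2\ll X^{O(c)}/E\le1$ for small $c$. This proves Theorem \ref{exp}. \qed

\chapter{L-functions}

\section{Central Values}

Define
\[
W(y)=\frac1{2\pi i}\int_{(1)}(\sqrt2\pi y)^{-s}e^{s^2}\frac{ds}s,\qquad
A_\psi(Y)=\sum_n\frac{\lambda_\psi(n)}{\sqrt n}\,W\Big(\frac n{kY}\Big).
\]
Then $W(y)$ is negligible for $y\ge k^\eps$, and $W(y)-1$ is negligible for $y\le k^{-\eps}$. For $\psi\in\mathcal B_l$ with $|l-k|\le N$, and $k^{-1}\le Y\le k$,
\begin{equation}\label{afe}
L(\tfrac12,\psi)=A_\psi(Y)+\varepsilon_\psi A_\psi(1/Y)+O(k^\eps).
\end{equation}
Indeed, the approximate functional equation \cite[Theorem 5.3]{ik} has the factor $\Gamma(l+1+s)/\Gamma(l+1)$ where we have $k^s$. On $\re s=\eps$ their ratio is $1+O(e^{O(|s|)}/N)$, and $L(\frac12+s,\psi)\lesssim N(1+|s|)$ by convexity.

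Using \eqref{afe} with $Y=1$ and $Y=\tau_1^2$, we also obtain
\begin{equation}\label{long}
L(\tfrac12,\psi)=(1+\varepsilon_\psi)\big(A_\psi(\tau_1^2)-A_\psi(1)+A_\psi(\tau_1^{-2})\big)+O(k^\eps).
\end{equation}
The merit of \eqref{long} is that it involves only $n=\tau^2k$ with $\tau\lesssim\tau_1^{-1}$ or $1\lesssim\tau\lesssim\tau_1$.

\section{The Kernel}

Let $w$ be a measurable function on $\R/2\pi\Z$ with $|w|\le1$, and let $\sigma\in{\rm SU}(2)$. Let $\eta$ be a fixed Schwartz function, and put $\eta_M(\theta)=M\eta(M\theta)$. Define
\[
Z_l=\sigma\int_0^{2\pi}(w*\eta_M)(\theta)\,\xi_\theta^{2l}\,d\theta\in\Har_l.
\]
By \eqref{coef}, $\|Z_l\|^2\ll1/N$ for $l\asymp k$.

Let $u_0\le u\le1$. A \emph{window of type} $u$ is a sequence $\varpi(l)$ such that
\[
\chi(\rho)=\sum_l\varpi(l)\,e^{2i(l-k)\rho}\qquad(\rho\in\R/\pi\Z)
\]
is supported on $|\rho|\ll u/V$ and is inert at scale $u/V$. Then $\varpi(l)\lesssim u/V$, and $\varpi(l)$ is negligible unless $|l-k|\lesssim V/u$. We may therefore restrict $l$ to $|l-k|\le N$.

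\begin{lem}\label{kernel}
Let $\varpi$ be a window of type $u$, let $R=\tau N$, and let $U$ be inert at scale $1$ and supported on $[1,4]$. For $\iota=0,1$,
\[
\sum_l\varpi(l)\sum_{\psi\in\mathcal B_l}\varepsilon_\psi^\iota\,|\langle Z_l,\psi\rangle|^2
\sum_n\frac{\lambda_\psi(n)}{\sqrt n}\,U\Big(\frac n{R^2}\Big)\ll\frac{\mathcal I(\Phi)}N
\]
up to a negligible error, with $\Phi$ a kernel of type $(\tau,u)$. For $\iota=0$ the lattice is $\sigma^{-1}\ord\sigma$. If $\chi$ is supported on $|\rho|\asymp u/V$, then $\Phi$ is supported on $|x_2|\asymp u$.
\end{lem}

\begin{proof}
Take $\iota=0$ first. The left side is
\[
\frac1{24}\sum_{\gamma\in\ord}\frac{U(|\gamma|^2/R^2)}{|\gamma|^2}\sum_l\varpi(l)\langle\gamma Z_l,Z_l\rangle.
\]
Open $Z_l$, use \eqref{coef}, and bound $w$ by $1$. We get
\[
\ll\int_T\Big|\sum_{\gamma\in\sigma^{-1}\ord\sigma}\frac{U(|\gamma|^2/R^2)}{|\gamma|^2}\,
\Phi_0\Big(\frac{t_\alpha\gamma}{|\gamma|}\Big)\Big|\,d\alpha,
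\]
where, for a Schwartz function $\tilde\eta$ on $\R^2$,
\[
\Phi_0(\gamma)=M^2\int_{\R^2}\tilde\eta(M\alpha)\sum_l\varpi(l)\,z(t_\alpha\gamma)^{2l}\,d\alpha.
\]
As $\Phi_0$ is even, we may suppose that $\re\gamma'>0$. Since $N=XM$, it remains to show that $X\Phi_0(\gamma/|\gamma|)$, cut off to $|\gamma|\asymp R$, is a kernel of type $(\tau,u)$.

Let $|\gamma|=1$ and $z(t_\alpha\gamma)=re^{i\rho}$. The sum over $l$ is negligible unless $1-r\lesssim1/k$. In that case it equals
\[
r^{2k}e^{2ik\rho}\sum_j\frac{(-i\log r)^j}{j!}\,\chi^{(j)}(\rho),
\]
where boundedly many terms give any required accuracy. So $\im(e^{i\alpha_1}\gamma')$ and $\im(e^{i\alpha_2}\gamma'')$ are $\lesssim1/N$, and $|\gamma''|\ll u/V$. Since $\alpha\lesssim1/M$, we deduce that $\im\gamma'\lesssim1/M$ and $\im\gamma''\lesssim1/N$.

Substitute $\alpha_1=-\arg\gamma'+\beta_1/N$ and $\alpha_2=\beta_2/M$. This produces the factor $M/N=1/X$, and the integrand is supported on $\beta\lesssim1$. Taylor's formula and $k=VM^2$ give
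\[
2k\rho=2k\arg z(\gamma)-2VM\beta_2\,\frac{\im\gamma''}{\re\gamma'}+(\text{inert}).
\]
Here the scales are $1$ for $\beta$ and $\re\gamma'$, $1/M$ for $\im\gamma'$, $u/V$ for $\re\gamma''$, and $1/N$ for $\im\gamma''$. The other factors are inert at the same scales. Integration by parts in $\beta_2$ now gives $\im\gamma''\lesssim1/(VM)$. On that region the middle term is inert at scale $1/(VM)$ in $\im\gamma''$, and $\rho-\arg z(\gamma)\lesssim1/k$. This is the required shape, with the stated support.

For $\iota=1$ use \eqref{root} and $T_2T_n=T_{2n}$, which replace $\ord$ by $\Pp$ and introduce the sign $(-1)^l$. Since $z(\gamma\qj)=iz(\gamma)$, the sign is absorbed by replacing $\gamma$ with $\gamma\qj$ and interchanging $\alpha_1,\alpha_2$. The same argument applies to the lattice $\sigma^{-1}\Pp\sigma\qj$.
\end{proof}

\section{A Weighted First Moment}

\begin{thm}\label{moment}
Uniformly in $w$ and $\sigma$,
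\[
\sum_{|l-k|\le k^\eps V}\Lc(Z_l)\lesssim\frac VN.
\]
\end{thm}

\begin{proof}
Fix a Schwartz function $\mathfrak f\ge0$ which has compactly supported Fourier transform and is at least $1$ on $[-1,1]$. By Poisson summation,
\[
\varpi_u(l)=\frac uV\,\mathfrak f\Big(\frac{u(l-k)}{k^\eps V}\Big)
\]
is a non-negative window of type $u$. We must show that $\sum_l\varpi_1(l)\Lc(Z_l)\lesssim1/N$. For any window, the errors in \eqref{afe} and \eqref{long} contribute $\lesssim1/N$.

First consider $\varpi_{u_0}$. Use \eqref{afe} with $Y=X^{\frac15}$, split the sums dyadically, and apply Lemma \ref{kernel}. The pieces with $\tau\lesssim X^{-\frac1{10}}$, which include all those containing $\varepsilon_\psi$, fall under Theorem \ref{exp}(a). The others fall under (b). Hence $\sum_l\varpi_{u_0}(l)\Lc(Z_l)\lesssim1/N$. Because $\Lc\ge0$, the same bound holds for every window of type $u_0$.

Now partition the function $\chi$ belonging to $\varpi_1$. This writes $\varpi_1$ as a window of type $u_0$, plus $O(\log k)$ windows of types $u\ge u_0$ whose $\chi$ is supported on $|\rho|\asymp u/V$. For the latter use \eqref{long} and Lemma \ref{kernel}. Every piece falls under Theorem \ref{exp}(a) or (c).
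\end{proof}

\chapter{Conclusion}

\section{The Sup-Norm Problem}

An $L^2$-normalized spherical harmonic of degree $\ell$ is bounded by $\sqrt{2\ell+1}$, and the zonal harmonics attain this. Hecke eigenfunctions are expected to be much flatter. Iwaniec--Sarnak \cite{is} lowered the exponent $\frac12$ to $\frac5{12}$ on arithmetic hyperbolic surfaces, and VanderKam \cite{vk} obtained the same exponent on the sphere. Blomer--Michel \cite{bm} extended the method to arithmetic ellipsoids. Theta series have since given stronger bounds for holomorphic forms \cite{ks} and in the level aspect \cite{kns}. We know of no published improvement of VanderKam's exponent.

For $\omega\in S^2$, let $Y_\mu^\omega$ $(|\mu|\le\ell)$ be the standard orthonormal basis of $\Har_\ell$ with pole $\omega$, the index $\mu$ being the angular momentum about $\omega$.

\begin{thm}\label{main}
There is an absolute $\delta>0$ such that, for all $\phi\in\mathcal B_\ell$ and all $\omega\in S^2$,
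\[
\sum_{|\mu|\le\ell^{2/5}}|\langle\phi,Y_\mu^\omega\rangle|^2\ll\ell^{-\frac15-2\delta}.
\]
\end{thm}

Since $|\phi(\omega)|=\sqrt{2\ell+1}\,|\langle\phi,Y_0^\omega\rangle|$, the single term $\mu=0$ gives the bound stated at the outset.

\begin{cor}
Every Hecke eigenfunction $\phi\in\mathcal B_\ell$, with Laplace eigenvalue $\lambda=\ell(\ell+1)$, satisfies
\[
\|\phi\|_\infty\ll\ell^{\frac25-\delta}\ll\lambda^{\frac15-\frac\delta2}.
\]
\end{cor}

The constant $\delta$ is small, and we have not optimized it. The expected bound $\ell^\eps$ is out of reach of this method: even with $X=1$ it would give the exponent $\frac38$. We have treated only the maximal order $\ord$, and we make no claim for hyperbolic surfaces.

\section{Proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\sigma$ with $\sigma\qi\sigma^{-1}=\omega$, and put $a(\theta)=\langle\sigma\xi_\theta^k,\phi\rangle$. The coefficient of $e^{2i\mu\theta}$ in $a$ has absolute value
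\[
2^{-\ell}\binom k{\ell+\mu}^{\frac12}|\langle\phi,Y_\mu^\omega\rangle|,
\]
and the numerical factor is $\asymp N^{-\frac12}$ for $|\mu|\le N$. Fix an even Schwartz function $\eta$ such that $\int\eta(\theta)e^{is\theta}d\theta$ has compact support and equals $1$ for $|s|\le2$. Choose $w$ with $|w|=1$ and $w\,(a*\eta_M)^2=|a*\eta_M|^2$. By Parseval's formula,
\begin{equation}\label{start}
\sum_{|\mu|\le M}|\langle\phi,Y_\mu^\omega\rangle|^2
\ll N\int_0^{2\pi}w\,(a*\eta_M)^2\,d\theta=N\langle\sigma f,\phi\otimes\phi\rangle,
\end{equation}
where
\[
f=2\iiint w(\theta)\,\eta_M(s+t)\,\eta_M(s-t)\;\xi_{\theta+s+t}^k\otimes\xi_{\theta+s-t}^k\,ds\,dt\,d\theta.
\]
This tensor is symmetric, and we may restrict the integral to $|t|\lesssim1/M$.

We compute its components by \eqref{cg}, using
\[
\det(\xi_t,\xi_{-t})=i\sin2t,\qquad
\xi_t\,\xi_{-t}=\tfrac12(e_+^2+2\cos2t\;e_+e_-+e_-^2).
\]
Since $C_j^2\sin^{2j}2t\le(4kt^2)^j/j!$, the component $f_j$ is negligible unless $j\lesssim V$. For such $j$ put $l=k-j$. The part of $f_j$ of angular momentum $\mu$ is that of $\int w(\theta)\xi_\theta^{2l}d\theta$ multiplied by
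\[
c_j(\mu)=2C_j\iint\eta_M(s+t)\,\eta_M(s-t)\,e^{2i\mu s}\,(i\sin2t)^j\,
\frac{m_l(t,\mu)}{m_l(0,\mu)}\,ds\,dt,
\]
where
\[
m_l(t,\mu)=\int_{-\pi}^\pi(\cos2t+\cos\beta)^l\,e^{-i\mu\beta}\,d\beta.
\]

Regard $\mu$ as a real variable. The integral over $s$ vanishes unless $\mu\ll M$, and it is $M$ times a function inert at scale $M$. We have
\[
\cos2t+\cos\beta=2\cos^2t\,\Big(1-\frac{\sin^2(\beta/2)}{\cos^2t}\Big),
\]
so the integral $m_l$ is concentrated on $|\beta|\lesssim1/N$. Hence for $\mu\ll M$ the quotient $m_l(t,\mu)/m_l(0,\mu)$ is $\cos^{2l}t$ times a function inert at scale $M$. By Stirling's formula,
\[
C_j\int_\R|2t|^je^{-lt^2}dt\ll\frac{2^{j/2}\,\Gamma(\frac{j+1}2)}{N\sqrt{j!}}\ll N^{-1}(1+j)^{-\frac14}.
\]
So $X(1+j)^{\frac14}c_j(\mu)$ is supported on $\mu\ll M$ and inert at scale $M$, uniformly in $j$.

Fix a second Schwartz function $\eta^*$ such that convolution with $\eta^*_M$ is the identity on these frequencies. Let $Z_l^{(s)}$ be the vector $Z_l$ formed with $\eta^*$ and the translate $w(\cdot-s)$. Fourier inversion in $\mu$ gives
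\[
\sigma f_j=X^{-1}(1+j)^{-\frac14}\int_\R d_j(s)\,Z_{k-j}^{(s)}\,ds,\qquad
d_j(s)\lesssim\frac M{(1+M|s|)^2}.
\]
By Cauchy's inequality for the form $\Lc$, and Theorem \ref{moment}, it follows that for $1\le J\lesssim V$
\[
\sum_{J\le1+j<2J}\Lc(\sigma f_j)\lesssim\frac1{X^2\sqrt J}\,\frac VN=\frac1{N\sqrt J}.
\]
Apply Theorem \ref{square} to each of these dyadic parts of $\sigma f$. We obtain
\[
|\langle\sigma f,\phi\otimes\phi\rangle|^2\lesssim\max_{J\lesssim V}\frac{\sqrt J}{kN}\lesssim\frac X{N^3}.
\]
Therefore the left side of \eqref{start} is $\lesssim(X/N)^{\frac12}=M^{-\frac12}$. Finally,
\[
M=k^{\frac{4+c}{10+2c}}=k^{\frac25+\frac c{50+10c}},
\]
so the theorem holds for every $\delta<c/(200+40c)$.
\end{proof}

\end{document}
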